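\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}

\begin{document}
\title[Pseudoconvex balls and trivalent graphs]{Homotopy groups of the space of strictly pseudoconvex balls and trivalent graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\geq 3$ the path component of the round ball in the space of strictly pseudoconvex domains in $\C^n$ has non-zero rational homotopy groups in infinitely many degrees. In $\C^3$ this happens in every even degree from four on. The classes are detected by Kontsevich's configuration space integrals for trivalent graphs. We construct them by extending Eliashberg's embedding theorem for handlebodies to families over spheres of any dimension, including handles of the critical index $n$.
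\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A strictly pseudoconvex ball is a compact domain in $\C^n$ which is diffeomorphic to $D^{2n}$ and whose boundary has positive definite Levi form. Strongly convex domains are examples, and Minkowski sums contract the space of these to the round ball. This paper is about the corresponding question for pseudoconvexity. Can the strictly pseudoconvex balls that are deformable to the round ball be deformed to it simultaneously? In other words, is the path component $\cP_n^0$ of the round ball contractible? This is a complex counterpart of Smale's problem on embedded spheres in $\R^3$, which Hatcher solved affirmatively \cite{Hat}.

For single domains and for paths, the theory in dimensions $n\geq 3$ is due to Eliashberg \cite{Eli} and to Cieliebak and Eliashberg \cite{CE1, CE2}. A domain built from handles of index at most $n$ is isotopic to a strictly pseudoconvex one, and smoothly isotopic flexible domains are isotopic through strictly pseudoconvex domains. Exotic Stein structures on the ball give other path components, which is why we single out $\cP_n^0$. We know of no earlier result on the homotopy groups of this component.

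We answer the question negatively for all $n\geq 3$. Let $\cA_\ell$ be the rational vector space of connected trivalent graphs with $2\ell$ vertices modulo the AS and IHX relations. It is non-zero for every $\ell\geq 1$. (See Section \ref{sec:main} for the full statement.)

\begin{theorem*}
For $n\geq 3$ and $\ell\geq 2$,
\[
\dim_\Q\ \pi_{\ell(2n-4)}(\cP_n^0)\otimes\Q\ \geq\ \dim_\Q \cA_\ell\ \geq 1 .
\]
Moreover, $\cP_n^0$ is not weakly equivalent to any finite-dimensional CW complex.
\end{theorem*}

The families are detected by their boundary sphere bundles. Kontsevich \cite{Kon} defined characteristic classes of such bundles by configuration space integrals, and Watanabe \cite{Wat} constructed bundles dual to these classes by surgery on trivalent graphs. Botvinnik and Watanabe \cite{BW} filled Watanabe's bundles by disc bundles with a single pair of handles in each fibre. They used this description, together with surgery in families, to construct metrics of positive scalar curvature. We take their handle description and their strategy as input. The non-triviality of the smooth bundles is entirely due to these authors.

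Our contribution is to make the fillings strictly pseudoconvex inside $\C^n$. The number of parameters is unbounded in terms of $n$, so general position is not available. Furthermore, in real dimension $2n$ the two handles of \cite{BW} have indices $n-1$ and $n$. The second is attached along a family of Legendrian spheres, for which there is no unconditional h-principle. We show that a loose chart can always be inserted continuously in the parameter, so that Murphy's theorem \cite{Mur} applies. We then attach Eliashberg's model handle in a family of holomorphic charts. For a single handle this is the known method of osculation and patching \cite{Eli, FK, Gom, CE1}.

Section \ref{sec:background} recalls the results on pseudoconvex domains and on graph surgery that we use. Definitions are in Section \ref{sec:def}, and Main Result is stated in Section \ref{sec:main}. Section \ref{sec:review} reviews three h-principles and the model handle. We make the cores of the handles totally real in Section \ref{sec:cores}, and thicken them to pseudoconvex handles in Section \ref{sec:handles}. Section \ref{sec:proof} completes the proof.

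\section{Background}\label{sec:background}

\subsection{Flexible domains}
A strictly pseudoconvex domain carries a Weinstein structure, well defined up to homotopy, which comes from a strictly plurisubharmonic defining Morse function \cite{CE1}. For $n\geq3$, a Weinstein structure is flexible if it is built by successively attaching handles of index less than $n$, and handles of index $n$ along loose Legendrian spheres. We call a domain \emph{flexible} if its Weinstein homotopy class contains a flexible structure.

\begin{theorem}\label{thm:CE}
\cite[Theorem 1.9 and Corollary 1.10]{CE2}
For $n\geq 3$, a flexible strictly pseudoconvex ball in $\C^n$ is isotopic to the round ball through strictly pseudoconvex domains.
\end{theorem}

\subsection{Kontsevich classes and graph surgery}
Let $d=2n-1\geq 5$, and let $\Diff_\partial(D^d)$ be the group of diffeomorphisms that are the identity near the boundary.

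\begin{theorem}\label{thm:Wat}
(\cite{Wat}; see \cite[Theorem 1.1]{BW}.)
Let $\ell\geq 2$. Configuration space integrals define a linear map
\[
Z_\ell:\pi_{\ell(d-3)}B\Diff_\partial(D^d)\otimes\Q\longrightarrow \cA_\ell .
\]
Surgery on trivalent graphs $\Gamma$ with $2\ell$ vertices gives elements $x_\Gamma\in\pi_{\ell(d-3)}B\Diff_\partial(D^d)$ whose images under $Z_\ell$ span $\cA_\ell$.
\end{theorem}

\begin{theorem}\label{thm:BW}
\cite[Theorems 1.3 and 2.3]{BW}
Each $x_\Gamma$ is represented by the top face of a bundle $E^\Gamma\to S^{\ell(d-3)}$ with fibre $D^d\times I$, trivialized on $D^d\times\{0\}\cup\partial D^d\times I$. This bundle is obtained from the product bundle by attaching one family of handles of index $n-1$ and one family of handles of index $n$, along families of framed spheres in the top face.
\end{theorem}

\begin{rem}
To see that $\cA_\ell\neq0$, replace $\ell-1$ vertices of the theta graph successively by triangles. The $\mathfrak{sl}_2$ weight system is non-zero on the theta graph, and each replacement multiplies it by a non-zero constant.
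\end{rem}

\section{Definition}\label{sec:def}

\subsection{Spaces of domains}
A domain is a compact codimension zero submanifold of $\C^n$ with smooth boundary.

\begin{definition}
Let $\cD_n$ be the space of domains, topologized as the disjoint union of the spaces $\Emb(W,\C^n)/\Diff(W)$ over all diffeomorphism types $W$. Let $\cP_n\subset\cD_n$ be the open subspace of strictly pseudoconvex domains, and let $\cP_n^0$ be its path component containing the unit ball. The oriented bundle of boundaries is classified by a map
\[
\partial:\cP_n^0\longrightarrow B\Diff^+(S^{2n-1}).
\]
\end{definition}

\begin{notation}
A family is parametrized by $\lambda\in S^j$, where $j\geq1$, and $\lambda_0$ is the base point. Families and homotopies are smoothed when necessary, and homotopies need not fix the base point. For $W\in\cP_n$, we write $\nu$ for the outward unit normal of $\partial W$ and $\xi=(\C\nu)^\perp$ for the complex tangent distribution. It is a contact structure. The Levi form is a Hermitian metric on $\xi$ whose imaginary part defines the conformal symplectic structure.
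\end{notation}

\subsection{Handles}
\begin{definition}
A $k$-disc \emph{attached} to a domain $W$ is an embedding $h:D^k\to\C^n$, transverse to $\partial W$, with $h^{-1}(W)=S^{k-1}$. It is \emph{normal} if $dh(u)u=-\nu$ for all $u\in S^{k-1}$.
\end{definition}

\begin{notation}
Fix $1\leq k\leq n$. Write points of $\C^k\times\C^{n-k}$ as $(w,\zeta)$ with $w=x+iy$, and put
\[
R=|x|,\qquad r=(|y|^2+|\zeta|^2)^{1/2},\qquad Q=1-R^2+2r^2 .
\]
The function $Q$ is strictly plurisubharmonic. The disc $D^k=\{R\leq1,\ r=0\}$ is attached to $\{Q\leq0\}$. For $0<\gamma<1$ put $B_\gamma=\{R\leq 1+\gamma,\ r\leq\gamma\}$.
\end{notation}

\begin{definition}\label{def:thick}
A \emph{profile} of size $\gamma$ is a smooth function $\Psi(R,r)$ on $\C^n$ which equals $Q$ outside $B_\gamma$, is negative on $\{r=0\}$, and has $\partial\Psi/\partial r>0$ for $r>0$.

Let $h$ be attached to $W$. A \emph{tubular chart} is an embedding $G$ into $\C^n$ of a neighbourhood of $D^k$, such that $G|_{D^k}=h$ and $G^{-1}(W)=\{Q\leq 0\}$ on this neighbourhood. Suppose that the neighbourhood contains $B_\gamma$. Replacing $G(\{Q\leq0\})$ by $G(\{\Psi\leq0\})$ in $W$ gives a domain, which we call a \emph{thickening} of $(W,h)$. In a family we allow the normal coordinates $(y,\zeta)$ to range over a Euclidean vector bundle on the parameter space.
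\end{definition}

This is the usual attachment of an embedded handle with rounded corners. Profiles of a given size form a convex set, and tubular neighbourhoods are unique up to isotopy, also with parameters. Hence the homotopy class of a family of thickenings, as a map to $\cD_n$, depends only on the homotopy class of the family $(W_\lambda,h_\lambda)$.

\begin{definition}
A \emph{family of handlebodies} is a sequence of families $W^0_\lambda,\dots,W^m_\lambda$ in which $W^0_\lambda$ is the unit ball and $W^i_\lambda$ is a thickening of $(W^{i-1}_\lambda,h^i_\lambda)$. The dimension of the disc $h^i_\lambda$ is the index of the $i$th handle.
\end{definition}

\subsection{Formal structures}
Let $V_k$ be the space of injective $\R$-linear maps $\R^k\to\C^n$. Let $V_k^\C\subset V_k$ consist of those whose complex linear extension $\C^k\to\C^n$ is injective. A disc $h$ is totally real if $dh$ takes values in $V_k^\C$.

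\begin{definition}
A family of discs $h_\lambda$ is \emph{formally totally real} if the map $S^j\to V_k$, $\lambda\mapsto dh_\lambda(0)$, is homotopic to a map into $V_k^\C$.
\end{definition}

This condition is invariant under homotopies of the family.

\begin{definition}
A \emph{formal isotropic embedding} of $S^{k-1}$ in a contact manifold $(Y,\xi)$ is a pair $(f,F^s)$. Here $f$ is an embedding, and $F^s:TS^{k-1}\to TY$, $s\in[0,1]$, is a homotopy of monomorphisms over $f$ such that $F^0=df$ and the image of $F^1$ is isotropic in $\xi$. The pair is \emph{genuine} if $F^s=df$ for all $s$. When $\dim Y=2k-1$ we say Legendrian instead of isotropic.
\end{definition}

\begin{definition}\label{def:formal}
Let $h$ be a normal disc attached to $W\in\cP_n$. A \emph{formal structure} on $h$ is a homotopy $A^s:D^k\to V_k$ with the following properties.
\begin{itemize}
\item[(1)] $A^0=dh$, and $A^1$ takes values in $V_k^\C$.
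\item[(2)] For $u\in S^{k-1}$, we have $A^s(u)u=-\nu$ and $A^s(u)(u^\perp)\subset T\partial W$.
\item[(3)] For $u\in S^{k-1}$, the space $A^1(u)(u^\perp)$ is isotropic in $\xi$.
\end{itemize}
Its restriction to $TS^{k-1}$ is a formal isotropic embedding in $\partial W$.
\end{definition}

\section{Main Result}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $n\geq3$, $\ell\geq2$ and $j=\ell(2n-4)$. The image of
\[
\partial_*:\pi_j(\cP_n^0)\otimes\Q\longrightarrow\pi_jB\Diff^+(S^{2n-1})\otimes\Q
\]
contains the image of every $x_\Gamma$, and has dimension at least $\dim\cA_\ell$.
\end{theorem}

\begin{cor}\label{cor:main}
For $n\geq3$, the space $\cP_n^0$ is not weakly equivalent to a finite-dimensional CW complex. For $n=3$, we have $\pi_{j}(\cP_3^0)\otimes\Q\neq0$ for every even $j\geq4$.
\end{cor}

The geometric part of the proof is the following version of Eliashberg's theorem for families.

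\begin{theorem}\label{thm:handlebodies}
Let $n\geq3$ and $j\geq 1$. Consider a family of handlebodies in $\C^n$ over $S^j$ whose handles have index between $1$ and $n$, and whose families of core discs are formally totally real. Then the map $S^j\to\cD_n$, $\lambda\mapsto W^m_\lambda$, is homotopic to a family of flexible strictly pseudoconvex domains.
\end{theorem}

\begin{rem}
The non-trivial families of Theorem \ref{thm:main} cannot be deformed to convex domains even through arbitrary smooth domains, although each member is deformable to the round ball through strictly pseudoconvex ones.
\end{rem}

\begin{rem}
We obtain lower bounds only. We do not know whether the families can be chosen polynomially convex. The method says nothing about $n=2$, where Theorem \ref{thm:Mur} below is false.
\end{rem}

\section{Review of the h-principles and of Eliashberg's handle}\label{sec:review}

In the first two theorems, $(Y,\xi)$ is a closed cooriented contact manifold of dimension $2n-1$.

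\begin{theorem}\label{thm:sub}
(Gromov \cite{Gro}; \cite[Section 12.4]{EM}, \cite[Chapter 7]{CE1}.)
Let $k<n$ and $j\geq0$. A family of formal isotropic embeddings $S^{k-1}\to Y$ over $D^j$ which is genuine over $\partial D^j$ is homotopic, relative to $\partial D^j$, to a genuine family.
\end{theorem}

A loose chart is a certain standard pair consisting of an open subset of a contact manifold and a Legendrian disc in it \cite{Mur}. A connected Legendrian submanifold is loose if it has a loose chart. We need only the following properties.

\begin{theorem}\label{thm:Mur}
(\cite{Mur}; for (a) and (b) see also \cite[Chapter 7]{CE1}.) Let $n\geq3$.
\begin{itemize}
\item[(a)] Every formal Legendrian embedding $S^{n-1}\to Y$ is homotopic to a genuine one.
\item[(b)] The flat Legendrian disc in a Darboux ball is homotopic to a genuine Legendrian disc with a loose chart, through formal Legendrian embeddings that are fixed outside a compact subset of the interior of the ball.
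\item[(c)] \cite[Theorem 1.3]{Mur} Let $(f_t,F^s_t)$, $t\in D^j$, be a family of formal Legendrian embeddings $S^{n-1}\to Y$ which is genuine over $\partial D^j$. Suppose that for some open set $U\subset Y$, the set $f_t^{-1}(U)$ and the restriction of $(f_t,F_t^s)$ to it are independent of $t$, and that this restriction is genuine and forms a loose chart with $U$. Then the family is homotopic relative to $\partial D^j$, through formal Legendrian embeddings, to a genuine family.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:tr}
(Gromov \cite{Gro}; \cite[Sections 19.3 and 19.4]{EM}.)
Let $k\leq n$, and let $h_\lambda:D^k\to\C^n$ be a family of embeddings. Suppose that $dh_\lambda$ is homotopic in $V_k$ to a family of maps into $V_k^\C$, by a homotopy which is constant near $\partial D^k$. Then $h_\lambda$ is isotopic to a family of totally real embeddings. The isotopy can be chosen fixed near $\partial D^k$ and arbitrarily $C^0$-small.
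\end{theorem}

\begin{theorem}\label{thm:model}
(Eliashberg \cite{Eli}; \cite[Section 4.1]{CE1}.)
For $1\leq k\leq n$ and every sufficiently small $\gamma>0$, there is a profile $\Psi$ of size $\gamma$ with $\partial\Psi/\partial R\leq 0$ and the following properties.
\begin{itemize}
\item[(1)] The origin is the only critical point, and near it $\Psi$ is a function of $Q$ with positive derivative.
\item[(2)] Away from the origin, the level sets of $\Psi$ are strictly pseudoconvex.
\end{itemize}
\end{theorem}

An explicit construction of such a hypersurface $\{\Psi=0\}$ is given in \cite[Proposition 3.1]{FK}. The other level sets are needed only in Lemma \ref{lem:flex}.

\section{Construction of the totally real cores}\label{sec:cores}

Throughout Sections \ref{sec:cores} and \ref{sec:handles}, we have $n\geq3$ and $1\leq k\leq n$, and $W_\lambda$ is a family in $\cP_n$. The goal of this section is the following.

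\begin{prop}\label{prop:cores}
A formally totally real family of $k$-discs attached to $W_\lambda$ is homotopic, through families of attached discs, to a family of normal totally real discs with isotropic boundaries. If $k=n$, the boundary sphere at $\lambda_0$ can be taken to be loose.
\end{prop}

Transverse outward vector fields form a convex set, so we may assume that the discs $h_\lambda$ are normal.

\subsection{Existence of a formal structure}
\begin{lemma}\label{lem:formal}
The family $h_\lambda$ has a family of formal structures.
\end{lemma}

\begin{proof}
We omit $\lambda$ from the notation. Since $D^k$ is contractible, the hypothesis gives a homotopy $A^s$ satisfying condition (1) of Definition \ref{def:formal}.

The group $GL_n(\C)$ acts transitively on $\C^n\setminus\{0\}$. By homotopy lifting, there are $g^s(u)\in GL_n(\C)$ for $u\in S^{k-1}$ with
\[
g^0(u)=1,\qquad g^s(u)(-\nu)=A^s(u)u .
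\]
Extend them over the disc by $g^s(x)=g^{s|x|}(x/|x|)$, and replace $A^s$ by $(g^s)^{-1}A^s$. The group $GL_n(\C)$ preserves $V_k^\C$, so (1) still holds. Now $A^s(u)u=-\nu$.

Next, subtract from $A^s(u)v$, for $v\perp u$, its component along $\nu$. This is the end of a linear homotopy which adds multiples of one column to the others. It therefore preserves $V_k$ and $V_k^\C$, and it does not change $A^0$. We obtain (2).

Finally we prolong the homotopy past $s=1$. First remove linearly the component of $A^1(u)v$ along $i\nu$. This stays in $V_k^\C$ for the same reason. We get a map $u^\perp\to\xi$ with injective complex linear extension. Polar decomposition deforms it canonically, through such maps, to one whose extension is an isometry for the Levi form. The image of $u^\perp$ is then isotropic, which is (3).

The deformations in the last two paragraphs were defined over $S^{k-1}$. They extend over $D^k$, preserving (1), by the homotopy extension property.
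\end{proof}

\subsection{The attaching spheres}
The manifolds $Y_\lambda=\partial W_\lambda$ form a bundle of contact manifolds over $S^j$, which need not be trivial.

\begin{lemma}[Attaching sphere lemma]\label{lem:spheres}
Every family $(f_\lambda,F^s_\lambda)$ of formal isotropic embeddings $S^{k-1}\to Y_\lambda$ is homotopic to a genuine family. If $k=n$, we can arrange that $f_{\lambda_0}$ is loose.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:sub} with $j=0$, or by Theorem \ref{thm:Mur}(a), and by homotopy extension, we may assume that the family is genuine at $\lambda_0$. Let $q:D^j\to S^j$ collapse $\partial D^j$ to $\lambda_0$. By Gray's stability theorem, $q^*Y$ is a trivial bundle of contact manifolds. In any trivialization the pulled-back family is genuine over $\partial D^j$, and a homotopy relative to $\partial D^j$ descends to $S^j$. So for $k<n$ the lemma follows from Theorem \ref{thm:sub}.

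Now let $k=n$. Choose $x_0\in S^{n-1}$, coordinates near $x_0$, and put $y_\lambda=f_\lambda(x_0)$.

\emph{Step 1. We make the family genuine at $x_0$.} The maps $F^s_\lambda(x_0)$ form a path of monomorphisms into $T_{y_\lambda}Y_\lambda$. Choose isotopies of $Y_\lambda$ fixing $y_\lambda$ whose derivatives move $df_\lambda(x_0)$ along this path, stationary for $\lambda=\lambda_0$. Apply them to $f_\lambda$, shorten the path at $x_0$ accordingly, and extend the resulting deformation of the formal data over $S^{n-1}$. Then $F^s_\lambda(x_0)=df_\lambda(x_0)$ for all $s$. In particular, $df_\lambda(x_0)$ is a frame of a Lagrangian subspace of $\xi$.

\emph{Step 2. We make the family standard near $x_0$.} Consider germs of coorientation preserving Darboux charts centred at $y_\lambda$ which send the standard Lagrangian frame to $df_\lambda(x_0)$. They form a weakly contractible space. Indeed, conjugation by contact dilations retracts them to linear charts, and the stabilizer of a Lagrangian frame in the positive conformal symplectic group is contractible. Hence there is a family of such charts
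\[
\varphi_\lambda:U_0\longrightarrow Y_\lambda,
\]
defined on one small closed ball $U_0$. Let $\iota$ be the standard parametrization of the flat Legendrian disc in $U_0$. By the Legendrian neighbourhood theorem, we can choose $\varphi_{\lambda_0}$ so that $f_{\lambda_0}=\varphi_{\lambda_0}\iota$ near $x_0$.

The maps $f_\lambda$ and $\varphi_\lambda\iota$ have the same $1$-jet at $x_0$. Interpolating between them with a cut-off function of small support is a $C^1$-small isotopy, stationary at $\lambda_0$. After it, and after a small deformation of $F_\lambda^s$, the family is genuine and equal to $\varphi_\lambda\iota$ near $x_0$. By compactness we can shrink $U_0$ so that, for every $\lambda$, the sphere meets $\varphi_\lambda(U_0)$ only in this flat disc.

\emph{Step 3. We insert a loose chart.} Apply the homotopy of Theorem \ref{thm:Mur}(b) in all the charts $\varphi_\lambda$ at once. The family is still genuine at $\lambda_0$. It now has a loose chart which is independent of $\lambda$ in the coordinates $\varphi_\lambda$.

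\emph{Step 4. We fix the chart.} Choose contactomorphisms $\tau_t:Y\to Y_{q(t)}$, $t\in D^j$, from a fixed contact manifold. The maps $\tau_t^{-1}\varphi_{q(t)}$ form a family of contact embeddings of $U_0$ over $D^j$. By contact isotopy extension along the radii of $D^j$, we can change the $\tau_t$ so that these embeddings are independent of $t$. The family $\tau_t^{-1}(f_{q(t)},F^s_{q(t)})$ now satisfies the hypotheses of Theorem \ref{thm:Mur}(c). The resulting homotopy is fixed over $\partial D^j$. So it descends to $S^j$ and leaves the loose sphere at $\lambda_0$ unchanged.
\end{proof}

\subsection{The interiors of the discs}
\begin{proof}[Proof of Proposition \ref{prop:cores}]
Choose formal structures $A^s$ by Lemma \ref{lem:formal}, and apply Lemma \ref{lem:spheres} to their restrictions to the boundary. Call the resulting homotopy $(f_t,F_t^s)$, again omitting $\lambda$. We lift it to a homotopy of discs with formal structures.

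Extend $f_t$ to an isotopy of $\partial W$. Extend this to an isotopy of $\C^n$ which preserves $W$ and is a product in a normal collar of $\partial W$. It moves $h$ through normal attached discs $h_t$. The maps $A^s_t$ are prescribed for $t=0$, for $s=0$ by $dh_t$, and over $S^{k-1}$ by $u\mapsto-\nu$ and $F^s_t$. On the face $s=1$, the prescribed values lie in $V_k^\C$ and are given on a retract of that face. So they extend to a map of the face into $V_k^\C$. The values are then given on
\[
D^k\times[0,1]_s\times\{0\}\ \cup\ \partial\bigl(D^k\times[0,1]_s\bigr)\times[0,1]_t .
\]
This is a retract of the whole product, so they extend to a map into $V_k$.

At $t=1$ the boundary of the disc is isotropic, and $A_1^s=dh_1$ over $S^{k-1}$ for all $s$. In particular $h_1$ is totally real near its boundary. Since $V_k^\C$ is open, we can deform $A^s_1$ to be independent of $s$ near the boundary. Theorem \ref{thm:tr} now makes the discs totally real. The isotopy is fixed near the boundary and $C^0$-small, so the interiors of the discs stay outside $W$.
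\end{proof}

\section{Construction of the pseudoconvex handles}\label{sec:handles}

\begin{prop}\label{prop:handles}
Let $h_\lambda$ be a family of normal totally real discs with isotropic boundaries, attached to $W_\lambda\in\cP_n$. Then their family of thickenings is homotopic in $\cD_n$ to a family $W^+_\lambda$ in $\cP_n$.
\end{prop}

We will arrange that the discs have \emph{holomorphic} tubular charts.

\subsection{Holomorphic coordinates along the discs}
Extend the $h_\lambda$ to a slightly larger disc. Let $N_\lambda$ be the Hermitian orthogonal complement of $dh_\lambda(0)\C^k$ in $\C^n$. These spaces form a vector bundle of rank $n-k$ over $S^j$. The functions $Q$ and $\Psi$ make sense on $\C^k\times N_\lambda$, because they are invariant under $U(n-k)$.

\begin{lemma}\label{lem:chart}
After an arbitrarily $C^\infty$-small ambient isotopy of the pairs $(W_\lambda,h_\lambda)$, there is a family of holomorphic embeddings $H_\lambda$ of a neighbourhood of $D^k$ in $\C^k\times N_\lambda$ into $\C^n$ such that
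\begin{itemize}
\item[(1)] $H_\lambda|_{D^k}=h_\lambda$, and
\item[(2)] $H_\lambda^{-1}(\partial W_\lambda)$ is tangent to $\{Q=0\}$ along $S^{k-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Parallel transport along rays gives complex isometries $L_\lambda(x)$ from $N_\lambda$ to the Hermitian complement of $dh_\lambda(x)\C^k$. Put
\[
G_\lambda(x+iy,\zeta)=h_\lambda(x)+i\,dh_\lambda(x)y+L_\lambda(x)\zeta .
\]
Since $h_\lambda$ is totally real, this is a smooth embedding of a neighbourhood of $D^k$, which can be chosen uniformly in $\lambda$.

At $u\in S^{k-1}$, the tangent space of $\{Q=0\}$ is the sum of $u^\perp\otimes\C$, $\R iu$ and $N_\lambda$. The derivative $dG_\lambda$ maps the first summand into $\xi$, because the boundary is isotropic. It maps $iu$ to $-i\nu$. It maps $N_\lambda$ into $(\C\nu)^\perp=\xi$, because $\nu$ is tangent to the disc. So $G_\lambda$ satisfies (1) and (2).

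Approximate $h_\lambda$ and $L_\lambda$ in the $C^\infty$ topology by maps $p_\lambda$ and $P_\lambda$ which are polynomial in $x$. They can be chosen smooth in $\lambda$, by the Weierstrass theorem and a partition of unity on $S^j$. Define
\[
\widetilde G_\lambda(x+iy,\zeta)=p_\lambda(x)+i\,dp_\lambda(x)y+P_\lambda(x)\zeta,
\qquad
H_\lambda(w,\zeta)=p_\lambda(w)+P_\lambda(w)\zeta .
\]
The map $H_\lambda$ is holomorphic and has the same $1$-jet along $D^k$ as $\widetilde G_\lambda$. On a fixed neighbourhood of $h_\lambda(D^k)$, the map $\widetilde G_\lambda G_\lambda^{-1}$ is as close to the identity as we wish. Cutting it off gives a diffeomorphism $\psi_\lambda$ of $\C^n$ close to the identity. Strict pseudoconvexity is $C^2$-open, so the linear isotopy from the identity to $\psi_\lambda$ moves $W_\lambda$ inside $\cP_n$.

Replace $(W_\lambda,h_\lambda)$ by $(\psi_\lambda W_\lambda,\psi_\lambda h_\lambda)$. Then $\widetilde G_\lambda$ satisfies (1) and (2), and hence so does $H_\lambda$. Finally, $H_\lambda$ is injective on $D^k$ with invertible derivative there. So it embeds a neighbourhood of $D^k$, uniformly in $\lambda$ by compactness.
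\end{proof}

\subsection{Matching the boundary with the quadric}
From now on we use $H_\lambda$ as coordinates near the discs.

\begin{lemma}[Patching lemma]\label{lem:patch}
After a homotopy of $W_\lambda$ in $\cP_n$, the domains have defining functions $\rho_\lambda$ which are strictly plurisubharmonic near $\partial W_\lambda$ and equal to $Q$ near $S^{k-1}$. During the homotopy the discs stay attached, and the tangent planes of the boundary along $S^{k-1}$ do not change.
\end{lemma}

\begin{proof}
Choose a family of defining functions, and omit $\lambda$. Along $S^{k-1}$, their differentials are positive multiples of $dQ$, by Lemma \ref{lem:chart}(2) and because the disc lies outside both $W$ and $\{Q<0\}$. After multiplying by a positive function, we have a defining function $\rho$ with the same $1$-jet as $Q$ along $S^{k-1}$. Replace it by $(e^{K\rho}-1)/K$ for a large constant $K$. This keeps the $1$-jet and makes $\rho$ strictly plurisubharmonic near $\partial W$.

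Let $\sigma$ be the distance to $S^{k-1}$ in our coordinates. Near $S^{k-1}$ there are constants $C,c>0$, independent of $\lambda$, such that
\[
|Q-\rho|\leq C\sigma^2,\qquad |d(Q-\rho)|\leq C\sigma,\qquad |\nabla^2\sigma|\leq C/\sigma,
\]
and such that the Levi forms of $\rho$ and $Q$ are at least $c$ times the Euclidean metric.

For any $\varepsilon,\delta>0$ there is a function $\chi:[0,\infty)\to[0,1]$ which equals $1$ near $0$, vanishes on $[\delta,\infty)$, and satisfies
\[
|\sigma\chi'(\sigma)|\leq\varepsilon,\qquad |\sigma^2\chi''(\sigma)|\leq\varepsilon .
\]
One takes a slowly varying function of $\log\sigma$. Put
\[
\rho_t=\rho+t\,\chi(\sigma)(Q-\rho),\qquad 0\leq t\leq1 .
\]
The Levi form of $\rho_t$ is a convex combination of those of $\rho$ and $Q$, plus terms that contain derivatives of $\chi(\sigma)$. By the estimates above, these terms are bounded by a constant times $\varepsilon$. So $\rho_t$ is strictly plurisubharmonic near $\partial W$ for small $\varepsilon$.

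The $C^1$-distance from $\rho_t$ to $\rho$ is $O(\delta)$. For small $\delta$, the sets $\{\rho_t\leq0\}$ therefore form a homotopy in $\cP_n$. The $1$-jet along $S^{k-1}$ is constant in $t$. Both $\rho$ and $Q$ are positive on the interior of $D^k$, so $\rho_t$ is too. The function $\rho_1$ equals $Q$ near $S^{k-1}$.
\end{proof}

\subsection{Attaching the model}
\begin{proof}[Proof of Proposition \ref{prop:handles}]
Apply Lemmas \ref{lem:chart} and \ref{lem:patch}. They change $(W_\lambda,h_\lambda)$ by a homotopy, so they do not change the homotopy class of the thickenings. Now $W_\lambda$ agrees with $\{Q\leq0\}$ near $S^{k-1}$, and both sets miss the rest of $D^k$. By compactness there is $\gamma>0$ such that, for every $\lambda$, the map $H_\lambda$ is an embedding on $B_{2\gamma}$ and
\[
H_\lambda^{-1}(W_\lambda)\cap B_{2\gamma}=\{Q\leq0\}\cap B_{2\gamma}.
\]
Thus $H_\lambda$ is a tubular chart. Take $\Psi$ from Theorem \ref{thm:model}, and let $W^+_\lambda$ be the thickening defined by $H_\lambda$ and $\Psi$. Each point of $\partial W^+_\lambda$ has a neighbourhood in which this boundary is either $\partial W_\lambda$ or a biholomorphic image of $\{\Psi=0\}$. Hence $W_\lambda^+$ is strictly pseudoconvex.
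\end{proof}

\begin{lemma}\label{lem:flex}
Suppose that $W_{\lambda_0}$ is flexible and, if $k=n$, that $h_{\lambda_0}(S^{n-1})$ is loose. If the approximation in Lemma \ref{lem:chart} is close enough and $\gamma$ is small enough, then every $W^+_\lambda$ is flexible.
\end{lemma}

\begin{proof}
The Weinstein homotopy class is constant along paths in $\cP_n$. So it is enough to treat $\lambda_0$, which we omit.

The hypotheses survive Lemmas \ref{lem:chart} and \ref{lem:patch}. Only looseness needs a comment. After Lemma \ref{lem:chart} the attaching sphere is Legendrian, by property (2) and because $H$ is holomorphic. Under Gray's identification of the boundaries it is $C^1$-close to the old sphere, and so it is Legendrian isotopic to it. During Lemma \ref{lem:patch} it remains Legendrian throughout.

Choose a strictly plurisubharmonic Morse function on $W$ which is a function of $\rho$, with positive derivative, on a collar of the boundary. Take $\gamma$ so small that $\{-3\gamma\leq\rho\leq0\}$ lies in this collar and $\rho=Q$ near $\{r=0,\ 1\leq R^2\leq1+3\gamma\}$ and on $W\cap B_{2\gamma}$. Replace $\rho$ by $\Psi$ on $B_\gamma$, where $\Psi>-3\gamma$ by monotonicity. After composing with a sufficiently convex increasing function, we get a strictly plurisubharmonic defining Morse function on $W^+$. It has exactly one new critical point, of index $k$.

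The involutions $(w,\zeta)\mapsto(\bar w,\bar\zeta)$ and $(w,\zeta)\mapsto(w,-\zeta)$ preserve $\Psi$, and hence the associated K\"ahler metric. Their common fixed set $\R^k$ is therefore invariant under the gradient flow. So the stable disc of the new critical point meets the level $\rho=-3\gamma$ in a round sphere of $\R^k$. The round spheres of $\R^k$ are isotropic in all the levels of $\rho$ from $-3\gamma$ to $0$. By Gray's theorem, $W^+$ is obtained up to Weinstein homotopy by attaching a $k$-handle to $W$ along $h(S^{k-1})$. This handle is subcritical or is attached along a loose sphere, so $W^+$ is flexible.
\end{proof}

\section{Proof of Main Result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:handlebodies}]
We use induction on the number of handles. The unit ball is flexible. Suppose that $W^{i-1}_\lambda$ is homotopic to a family of flexible strictly pseudoconvex domains. By isotopy extension, the homotopy is induced by a family of ambient isotopies. Apply these to the remaining handles. Their cores stay formally totally real, so we may assume that $W^{i-1}_\lambda$ itself lies in $\cP_n$ and is flexible. Proposition \ref{prop:cores}, Proposition \ref{prop:handles} and Lemma \ref{lem:flex} then give the assertion for $W^i_\lambda$.
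\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $d=2n-1$, so that $j=\ell(d-3)$. Extension by the identity gives
\[
e_*:\pi_jB\Diff_\partial(D^d)\longrightarrow\pi_jB\Diff^+(S^d).
\]
This map is injective, because the fibration $\Diff_\partial(D^d)\to\Diff^+(S^d)\to SO(d+1)$ has a section. The group $\pi_0\Diff^+(S^d)$ acts trivially on its image, because every orientation preserving diffeomorphism is isotopic to one supported outside $D^d$.

Fix $\Gamma$, and round the corners of the bundle $E^\Gamma$ of Theorem \ref{thm:BW}. We get a $D^{2n}$-bundle whose boundary represents $e_*x_\Gamma$. It is built from a constant ball by attaching two families of parametrized handles, of indices $n-1$ and $n$.

We first embed this bundle in $\C^n$. The space of embeddings $D^{2n}\to\C^n$ with a prescribed $1$-jet at an interior point is contractible. So there are fibrewise embeddings of $E^\Gamma$ with the standard $1$-jet at the centre of the constant ball. For the same reason, their restrictions to that ball are isotopic, as a family, to the standard embedding. By isotopy extension we may assume that they are standard there. We now have a family of handlebodies in $\C^n$.

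For each of the two handles, the derivative of its parametrization at its centre is a map $S^j\to GL_{2n}(\R)$. Since $j$ is even and positive, $\pi_jGL_{2n}(\R)$ is finite. Pull the family back by a self-map of $S^j$ of a suitable degree $M>0$. Then both maps become null-homotopic. The derivative of a core disc consists of the first $k$ columns of such a map, and $V_k$ is connected. So both families of cores are formally totally real.

By Theorem \ref{thm:handlebodies}, the pulled-back family is homotopic in $\cD_n$ to a family of flexible strictly pseudoconvex balls. By Theorem \ref{thm:CE}, this family lies in $\cP_n^0$. Its boundary bundle represents $M e_*x_\Gamma$, since a homotopy of domains does not change the isomorphism class of the boundary bundle. Join the family to the base point by a path. As the action of $\pi_0\Diff^+(S^d)$ on $e_*x_\Gamma$ is trivial, we obtain an element $y_\Gamma\in\pi_j(\cP_n^0)$ with
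\[
\partial_*y_\Gamma=M\,e_*x_\Gamma .
\]
By Theorem \ref{thm:Wat}, the $x_\Gamma$ span a rational vector space of dimension at least $\dim\cA_\ell$. Since $e_*$ is injective, so do the $\partial_*y_\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $n=3$ we have $\ell(2n-4)=2\ell$, which gives the second assertion.

For the first, suppose that $X\to\cP_n^0$ is a weak equivalence from a finite-dimensional CW complex. Let $X'\to X$ be the bundle of oriented tangent frames of the boundary spheres. Its fibre is homotopy equivalent to $SO(2n)$. So the homology of $X'$ vanishes in all large degrees, and $\pi_j(X')\otimes\Q\cong\pi_j(X)\otimes\Q$ for large $j$.

Bundles of $d$-spheres with a framed point are classified by $B\Diff_\partial(D^d)$. Thus $\partial$ lifts to a map $X'\to B\Diff_\partial(D^d)$. By Theorem \ref{thm:main}, this map is non-zero on $\pi_j\otimes\Q$ for infinitely many $j$. Boundary connected sum makes $B\Diff_\partial(D^d)$ a connected H-space, so its rational Hurewicz map is injective \cite{MM}. Hence $H_j(X';\Q)\neq0$ for infinitely many $j$, a contradiction.
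\end{proof}

\end{document}
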